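\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,booktabs}
\usepackage[round]{natbib}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\newtheorem{definition}{Definition}
\newcommand{\PCE}{\mathsf{PCE}}
\newcommand{\APCE}{\mathsf{APCE}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\norm}[1]{\lVert #1\rVert_1}

\title{Perfect Correlated Equilibrium Is Undecidable\\ in Sequential Games}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study \emph{perfect correlated equilibria} (PCEs) of sequential (\emph{i.e.}, extensive-form) games: trembling-hand perfect equilibria of the game extended with a device that sends private signals before play. Recommended strategies are known not to suffice as signals for this notion. We show that no computable set of signals does. In finite two-player games with perfect recall and no chance moves, it is undecidable whether a given leaf is the outcome of a PCE. The same holds for every notion lying between PCE and its relaxation in which the device may vary with the trembles. Moreover, optimal welfare admits no nontrivial approximation algorithm, and the equilibrium correspondence is not semi-algebraic. The proof uses the probabilities of the players' mistakes to store the configurations of a counter machine, while their incentives enforce its transitions. Then, we isolate the cause of undecidability: the relaxed notion has a finite revelation principle as soon as signals are disclosed only during play, or perfection is replaced with quasi-perfection. Finally, we prove that optimizing over extensive-form perfect correlated equilibria is $\mathsf{NP}$-hard in two-player games without chance, answering a question of Marchesi and Gatti.
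\end{abstract}

\section{Introduction}

A \emph{correlated equilibrium} (CE) \citep{aumann74} is a Nash equilibrium (NE) of an \emph{extended game}, in which a device first sends a private signal to each player. Algorithms for CEs rest on the \emph{revelation principle}: signals can be replaced with recommended strategies, so the CEs of a finite game form a polytope. In sequential (\emph{i.e.}, extensive-form) games this polytope has exponentially many variables. Optimizing over it is $\mathsf{PSPACE}$-hard, and finding one of its points is in $\mathsf{PPAD}$ \citep{cheval25,cheval26}; see also \citet{anagnostides26} for hardness in polytope games. The \emph{extensive-form correlated equilibrium} (EFCE) of \citet{vonstengel08} discloses recommendations one move at a time, and one can be found in polynomial time \citep{huang08}.

Like NEs, CEs may rely on irrational behavior off the equilibrium path. The classical remedy is the \emph{perfect equilibrium} (PE) of \citet{selten75}, which requires optimality against vanishing mistakes, or \emph{trembles}. PEs are computationally well understood. They form a semi-algebraic correspondence \citep{blume94}, and the complexity of computing or approximating one is known \citep{farina17,etessami21}.

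The combination of the two ideas is less well understood. \citet{dhillon96} define a \emph{perfect correlated equilibrium} (PCE) of a strategic-form game as a PE of some extended game. They show that the revelation principle fails for it. They also introduce a relaxation, the \emph{approximately perfect correlated equilibrium} (APCE), which they characterize completely. Other refinements of CE keep direct recommendations by modeling mistakes differently \citep{myerson86,luo22,kline26}. For multistage games with communication, \citet{sugaya21} show that the revelation principle fails for sequential equilibrium, yet characterize its outcomes through canonical mechanisms. Thus, the usual response to a failure of the revelation principle has been to look for another finite description.

\citet{marchesi21} bring perfect correlation to sequential games. Their \emph{extensive-form perfect correlated equilibrium} (EFPCE) imposes perfection on the extended game of the EFCE. They leave open three directions: optimizing over EFPCEs in two-player games without chance, combining perfection with other forms of correlation such as Aumann's, and replacing perfection with the \emph{quasi-perfection} of \citet{vandamme84}.

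\paragraph{Original Contributions}
We prove that Aumann's correlation and Selten's perfection, applied together to a finite sequential game, give an undecidable solution concept. No algorithm can distinguish games in which some PCE reaches a given leaf with probability one from games in which every APCE reaches it with probability zero (Theorem~\ref{thm:outcome}). Hence, undecidability does not depend on whether the device is fixed or trembles as well. Two players suffice, with no chance moves. Similarly, no algorithm can tell whether both players can get almost the maximum utility or must get almost the minimum (Theorem~\ref{thm:payoff}). It follows that there is no revelation principle with a computable number of signals, and no description of PCEs by polynomial inequalities in the utilities. In particular, the finite characterization of APCEs does not extend to sequential games.

Then, we show that two features are both needed: a player learns in advance how likely her own later mistakes are, and she takes them into account. If either is removed, the relaxed notion has a finite revelation principle and is decidable (Theorem~\ref{thm:revelation}). Finally, we show that optimizing over EFPCEs is $\mathsf{NP}$-hard in two-player games without chance (Theorem~\ref{thm:np}).

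Undecidability is known for constrained NEs of stochastic games, where it comes from the infinite horizon \citep{ummels11}. Here the tree is finite, and the computation takes place in the device. The simulation of machines by piecewise affine maps is standard \citep{koiran94}. Closest in spirit is the result of \citet{stein11} that the CEs of polynomial games, which have a continuum of actions, cannot be described by finitely many moments. Our reduction shows that trembles create such a continuum inside a finite game.\footnote{All the proofs are in Appendix~\ref{app:proofs}.}

\section{Preliminaries}

\subsection{Extensive-Form Games}

An \emph{extensive-form game} (EFG) $\Gamma$ is a finite game tree with information sets (infosets). All our EFGs have perfect recall, and those given as inputs have rational utilities and chance probabilities. We write $A(I)$ for the set of actions at infoset $I$. A \emph{behavior profile} $\beta$ assigns a distribution over $A(I)$ to each $I$. It is \emph{completely mixed} if every action has positive probability. An \emph{outcome} is a distribution over the leaves.

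\subsection{Nash Equilibrium and Its Refinements}

Let $\beta$ be completely mixed. The \emph{value} of $a\in A(I)$ is the expected utility of the player who moves at $I$, given that $I$ is reached, $a$ is played, and $\beta$ is followed afterwards. An action of maximum value is a \emph{best response}.

\begin{definition}
A completely mixed profile is \emph{$\eta$-perfect} if every action that is not a best response has probability at most $\eta$. A PE is a limit of $\eta$-perfect profiles as $\eta\to0$.
\end{definition}

This is equivalent to Selten's definition through perturbed games \citep{myerson78,vandamme91}. Notice that values include the effect of the player's own later mistakes. If they are instead computed with her own later moves chosen optimally, we obtain \emph{$\eta$-quasi-perfect} profiles.

\subsection{Correlation in Extensive-Form Games}

A \emph{normal-form device} is a distribution $\mu$ over a finite set of signal profiles, with one signal per player. In the extended game $\Gamma^{\mathrm{ext}}(\mu)$, chance draws a profile, each player learns her own signal, and $\Gamma$ is played. An \emph{extensive-form device} draws instead one signal per infoset, which its owner learns upon reaching that infoset. Signals of probability zero are discarded. An EFPCE is an extensive-form device whose signals are recommended actions, such that following them is a PE of the extended game.

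The following are the notions of \citet{dhillon96}, stated for EFGs.

\begin{definition}
$\PCE(\Gamma)$ is the set of outcomes of $\Gamma$ induced by a PE of $\Gamma^{\mathrm{ext}}(\mu)$ for some normal-form device $\mu$. $\APCE(\Gamma)$ is the set of limits of outcomes induced by $\eta_t$-perfect profiles of $\Gamma^{\mathrm{ext}}(\mu_t)$, where the $\mu_t$ are arbitrary normal-form devices and $\eta_t\to0$.
\end{definition}

Clearly, $\emptyset\ne\PCE(\Gamma)\subseteq\APCE(\Gamma)$. The larger set also contains the PE outcomes of $\Gamma$ preceded by any finite, payoff-irrelevant communication phase, with or without a mediator. Indeed, the private histories at the end of that phase form a normal-form device.

\subsection{Counter Machines}

A \emph{two-counter machine} $\M$ has a finite set $Q$ of states, including an initial, an accepting, and a rejecting one. It starts with both counters at zero, and it halts in the accepting or rejecting state. Every other state carries one of two instructions. The first increments a given counter and moves to a given state. The second tests whether a given counter is zero, decrements it if it is not, and moves to one of two given states accordingly.

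These machines simulate Turing machines \citep{minsky67}. Thus, accepting and rejecting machines are \emph{recursively inseparable} \citep{rogers67}: no algorithm that halts on every input answers yes on all accepting machines and no on all rejecting ones.

\section{Undecidability of Perfect Correlated Equilibria}

Our main results are the following two reductions.

\begin{theorem}\label{thm:outcome}
Given a two-counter machine $\M$, one can compute a two-player EFG $\Gamma$ without chance and a leaf $z^*$ such that:
\begin{itemize}
\item if $\M$ accepts, some outcome in $\PCE(\Gamma)$ gives probability $1$ to $z^*$;
\item if $\M$ rejects, every outcome in $\APCE(\Gamma)$ gives probability $0$ to $z^*$.
\end{itemize}
\end{theorem}

\begin{theorem}\label{thm:payoff}
Given $\M$ and a rational $\delta\in(0,\frac12)$, one can compute a two-player EFG $\Gamma$ without chance and with utilities in $[0,1]$ such that:
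\begin{itemize}
\item if $\M$ accepts, some outcome in $\PCE(\Gamma)$ gives both players at least $1-\delta$;
\item if $\M$ rejects, every outcome in $\APCE(\Gamma)$ gives both players at most $\delta$.
\end{itemize}
\end{theorem}

Both theorems concern the smallest notion in one case and the largest in the other. Hence, they apply to everything in between.

\begin{corollary}\label{cor:sandwich}
Let $\mathsf S$ be any solution concept with $\PCE(\Gamma)\subseteq\mathsf S(\Gamma)\subseteq\APCE(\Gamma)$ for all $\Gamma$. It is undecidable whether a given outcome belongs to $\mathsf S(\Gamma)$. Moreover, for utilities in $[0,1]$ and any constant $\epsilon<\frac12$, no algorithm estimates the supremum over $\mathsf S(\Gamma)$ of the players' average utility within additive error $\epsilon$.
\end{corollary}

Error $\frac12$ is achieved by always answering $\frac12$. The next corollary rules out a revelation principle for both PCEs and APCEs, whatever its signals are meant to encode.

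\begin{corollary}\label{cor:signals}
There is no computable function $K(\Gamma)$ such that every outcome in $\PCE(\Gamma)$ is a limit, as $\eta\to0$, of outcomes of $\eta$-perfect profiles for normal-form devices with at most $K(\Gamma)$ signals per player.
\end{corollary}

The last one contrasts with the theorem of \citet{blume94} for PEs.

\begin{corollary}\label{cor:semialg}
There are a two-player game tree, a leaf $z^*$, and utilities depending affinely on a parameter $\alpha\in[0,1]$ such that the set of values of $\alpha$ for which $z^*$ is a PCE outcome has infinitely many connected components. The same holds for APCEs. Hence, neither correspondence is semi-algebraic.
\end{corollary}

\section{From Counter Machines to Trembles}\label{sec:reduction}

The reduction has three components: \emph{(i)} an undecidable problem about conditional expectations; \emph{(ii)} a representation of that problem by menus of linear forms; and \emph{(iii)} a game in which the players' trembles must solve it. We write $\Delta$ for the unit simplex of $\R^d$.

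\paragraph{Averaging Systems}
The intermediate problem is the following.

\begin{definition}
An \emph{averaging system} is a finite family of pairwise disjoint, nonempty rational polytopes $P_j\subseteq\R^d$, each with a rational affine map $f_j:\R^d\to\R^d$. Let $P$ be their union, and let $f:P\to\R^d$ agree with $f_j$ on $P_j$. A \emph{solution} is a pair $(Y,Y')$ of $P$-valued random vectors, distributed like $(Y',Y)$, such that
\[
\E[f(Y')\mid Y]=Y .
\]
The system is \emph{normalized} if every $x\in P\cup f(P)$ lies in $\Delta$ and satisfies $x_1>\dots>x_d>0$.
\end{definition}

Up to scale, $Y$ will be a player's belief about her opponent's mistakes, and $f(Y)$ will describe her own mistakes.

\begin{lemma}\label{lem:machine}
Given $\M$, one can compute a normalized averaging system that has a finitely supported solution if $\M$ accepts, and no solution at all if $\M$ rejects.
\end{lemma}

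In the intended solution, $Y$ and $Y'$ encode consecutive steps of the run. Each step is twice as likely to be paired with its predecessor as with its successor. By symmetry, this is only possible if the initial step has positive probability. A variance argument then forces every later step to be present.

\paragraph{Menus}
Next, we extend $f$ to a map that loses mass outside $P$ and that a player can evaluate by choosing from menus.

\begin{lemma}\label{lem:menus}
Given a normalized averaging system, one can compute finite lists $\G,\HH_1,\dots,\HH_d$ of linear forms on $\R^d$, with nonnegative rational coefficients, as follows. Let
\[
G(y)=\max_{g\in\G}g(y),\qquad H_k(y)=\max_{h\in\HH_k}h(y),\qquad F_k=G-H_k,
\]
and let $F^+$ be the coordinate-wise positive part of $F=(F_1,\dots,F_d)$. Then:
\begin{enumerate}
\item[(a)] $F=f$ on $P$;
\item[(b)] $\norm{F^+(y)}<1$ for every $y\in\Delta\setminus P$;
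\item[(c)] each $\HH_k$ contains the zero form, and $H_k\ge1$ on $\Delta$.
\end{enumerate}
\end{lemma}

\paragraph{The Game}
In the game $\Gamma_0$, player $1$ goes through the decision tree below. Then player $2$ goes through a copy of it, without observing any of her moves. The tree has stages $k=1,\dots,d$.
\begin{itemize}
\item At infoset $I_k$, the player chooses \emph{stay} or \emph{quit}. If she quits, she picks a form in $\HH_k$ and makes no further move. If she stays, she goes to $J_k$.
\item At infoset $J_k$, she chooses \emph{stay} or \emph{slip}. If she slips, she makes no further move. If she stays and $k<d$, she goes to $I_{k+1}$.
\item If she stays at $J_d$, she \emph{finishes} by picking a form in $\G$.
\end{itemize}
For each player, define $s\in\{0,1\}^d$ by setting $s_k=1$ if and only if she slips at some stage $j\ge k$. Let $q\in\{0,1\}$ indicate whether she quits. Writing $s'$ and $q'$ for the opponent's quantities, a player's utility is as follows.
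\begin{center}
\begin{tabular}{lccc}
\toprule
Her last move & finish with $g\in\G$ & quit with $h\in\HH_k$ & slip\\
\midrule
Her utility & $g(s')$ & $h(s')+q'$ & $-1$\\
\bottomrule
\end{tabular}
\end{center}

To see the idea, let $x$ be the expectation of $s$ given a player's signal, and let $y$ be the expectation of $s'$. Quitting at $I_k$ is worth about $H_k(y)$. Staying is worth about $G(y)-x_k$, since she may slip later. Thus, she stays throughout only if, roughly, $x\le F(y)$. On average $x$ and $y$ are equal, while $F$ never increases mass. So the inequality must be tight, and $y$ must be proportional to a point of $P$. The next two lemmas make this precise.

\begin{lemma}\label{lem:complete}
If the system has a finitely supported solution, there is a normal-form device $\mu$ such that $\Gamma_0^{\mathrm{ext}}(\mu)$ has a PE in which both players finish with probability one.
\end{lemma}

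\begin{lemma}\label{lem:sound}
If the system has no solution, there is $\eta_0>0$ with the following property. For every normal-form device $\mu$, every $\eta\le\eta_0$, and every $\eta$-perfect profile of $\Gamma_0^{\mathrm{ext}}(\mu)$, each player finishes with probability at most $\eta$, whatever her signal.
\end{lemma}

Crucially, $\eta_0$ does not depend on the device, which may be arbitrarily large and may induce trembles of very different magnitudes. Theorems~\ref{thm:outcome} and~\ref{thm:payoff} follow by rewarding or penalizing a player when her opponent finishes.

\section{Extensive-Form Devices and Quasi-Perfection}

In $\Gamma_0$, a player knows at $I_k$ how likely she is to slip later, and this affects her choice. An extensive-form device can withhold this information, and quasi-perfection makes it irrelevant. We show that either change restores a finite description.

\paragraph{A Revelation Principle}
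Vary the definition of $\APCE(\Gamma)$ by choosing normal-form or extensive-form devices, and $\eta$-perfect or $\eta$-quasi-perfect profiles. A \emph{canonical signal} for an infoset $I$ is a pair $(a,B)$ with $a\in A(I)$ and $B\subseteq A(I)\setminus\{a\}$. It recommends $a$ and marks the mistakes in $B$ as the more likely ones. A device is \emph{canonical} if it draws one such pair per infoset. In the normal-form case, each player receives all her pairs at the start.

\begin{theorem}\label{thm:revelation}
For each of the three variants other than $\APCE(\Gamma)$ itself, and for any number of players, canonical devices give the whole set of limit outcomes. This set is semi-algebraic, and a description of it can be computed from $\Gamma$.
\end{theorem}

This is in the spirit of the strategic-form characterization of \citet{dhillon96}. Together with Corollary~\ref{cor:sandwich}, it classifies the membership problem for the four variants.
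\begin{center}
\begin{tabular}{lcc}
\toprule
 & Perfection & Quasi-perfection\\
\midrule
Normal-form devices & \textbf{undecidable} & decidable\\
Extensive-form devices & decidable & decidable\\
\bottomrule
\end{tabular}
\end{center}

\paragraph{Optimizing over EFPCEs}
In two-player games without chance, one can optimize over EFCEs in polynomial time \citep{vonstengel08}. \citet{marchesi21} ask whether a compact representation allows the same for EFPCEs. Unless $\mathsf P=\mathsf{NP}$, it does not.

\begin{theorem}\label{thm:np}
In two-player EFGs without chance in which each player moves at most twice, it is $\mathsf{NP}$-hard to decide whether a given pure profile is a PE. It is also $\mathsf{NP}$-hard to decide whether some EFPCE attains a given social welfare.
\end{theorem}

The first statement was known for three players \citep{hansen10}. In our reduction, a player's own later mistakes take the place of the third player.

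\section{Discussion and Future Works}

Correlated equilibria and perfect equilibria of finite games each have a finite algebraic description. We showed that their combination in sequential games has none. This gives a new reason for disclosing signals during play, as the EFPCE does, and for preferring quasi-perfection when signals come first.

Our results concern the set of equilibria and optimization over it. They do not prevent finding a single PCE, since every PE is one. Moreover, Theorem~\ref{thm:revelation} lets the device vary with $\eta$. We do not settle decidability for a \emph{fixed} extensive-form device with arbitrary signals, or for PCEs of strategic-form games with three or more players.

Finally, our games rely on exact ties in the utilities. It would be interesting to know whether PCEs become decidable for generic utilities, and to determine the complexity of the three decidable variants.

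\appendix
\section{Proofs of Theorems and Lemmas}\label{app:proofs}

We first prove the four lemmas, and then the theorems and corollaries in the order in which they are stated.

\subsection*{Proof of Lemma~\ref{lem:machine}}

\paragraph{Configurations}
Let $D=|Q|+2$. A \emph{configuration} is a vector $(e_p,\alpha_1,\alpha_2)\in[0,1]^D$, where $e_p$ is the unit vector of a state $p\in Q$. Counter value $n$ is encoded as $2^{-n}$.

An increment of counter $i$ gives one \emph{branch}, which halves $\alpha_i$. A test of counter $i$ gives two. One applies when $\alpha_i=1$ and leaves it unchanged. The other applies when $\alpha_i\le\frac12$ and doubles it. Each branch also updates the state. We write $a\to b$ if a branch leads from $a$ to $b$. The pairs $(a,b)$ of a branch form a rational polytope, and at most one branch applies to any $a$.

Let $c_0\to c_1\to\cdots$ be the run of $\M$. By prefixing an increment and a decrement, we may assume that $c_1$ is not halting.

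\paragraph{The system}
Vectors consist of three blocks, indexed by a \emph{phase} $\phi\in\mathbb Z/3\mathbb Z$, each of dimension $1+2D$. For $a,b\in[0,1]^D$, let $[\phi,a,b]$ be the vector whose block $\phi$ is $(1,a,b)$ and whose other blocks are zero. There are three kinds of polytopes.
\begin{itemize}
\item \emph{Start.} The single point $[1,c_0,c_1]$, mapped to $[0,0,c_0]$.
\item \emph{Middle.} For each phase $\phi$ and each branch, all the points
\[
\tfrac23[\phi-1,a^-,a]+\tfrac13[\phi+1,b,b^+]
\]
with $a\to b$ by that branch and $a^-,b^+\in[0,1]^D$. Such a point is mapped to $[\phi,a,b]$.
\item \emph{End.} For each $\phi$, all the points $[\phi-1,a^-,a]$ with $a$ an accepting configuration and $a^-\in[0,1]^D$. Such a point is mapped to $[\phi,a,0]$.
\end{itemize}
Each map is affine on its polytope. The first coordinates of the three blocks distinguish middle points from the others, and they determine $\phi$ for middle and end points. The vector $a$ determines the branch. The start point is not an end point, because $c_1$ is not accepting. Hence, the polytopes are disjoint.

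\paragraph{Accepting machines}
Suppose that $c_T$ is accepting. Define
\[
x_0=[0,0,c_0],\qquad x_t=[t,c_{t-1},c_t]\ \ (1\le t\le T),\qquad x_{T+1}=[T+1,c_T,0].
\]
Let $y_0=x_1$, let $y_t=\frac23x_{t-1}+\frac13x_{t+1}$ for $1\le t\le T$, and let $y_{T+1}=x_T$. Then $y_t\in P$ and $f(y_t)=x_t$ for all $t$. Draw $t\in\{0,\dots,T\}$ with probability proportional to $2^{-t}$, and let $(Y,Y')$ be $y_t$ and $y_{t+1}$ in uniformly random order. An interior index is paired with its predecessor with conditional probability $\frac23$. Thus, $(Y,Y')$ is a solution.

\paragraph{Rejecting machines}
Suppose that $c_T$ is rejecting and that $(Y,Y')$ is a solution. Write $f(Y)=[\Phi,A,B]$ and $f(Y')=[\Phi',A',B']$. The first coordinates of the blocks in $\E[f(Y')\mid Y]=Y$ show that $\Phi'=\Phi\pm1$ almost surely. They also show that the event $W=\{\Phi'=\Phi+1\}$ satisfies
\[
\Pr(W\mid Y)=1,\ \tfrac13,\ 0\qquad\text{at start, middle, and end points, respectively.}
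\]
Exchanging $Y$ and $Y'$ exchanges $W$ with its complement, so $\Pr(W)=\frac12$. Hence, the start point has positive probability.

The remaining coordinates of blocks $\Phi+1$ and $\Phi-1$ give, for all three kinds of points,
\[
\E[A'\one_W\mid Y]=\Pr(W\mid Y)\,B,\qquad \E[B'\one_{W^c}\mid Y]=\Pr(W^c\mid Y)\,A .
\]
By symmetry, the second identity becomes $\E[B\one_W\mid Y']=\Pr(W\mid Y')\,A'$. Take the inner product of the first identity with $B$, and of this last one with $A'$. We get
\[
\E[\langle B,B\rangle\one_W]=\E[\langle A',B\rangle\one_W]=\E[\langle A',A'\rangle\one_W].
\]
Therefore, $A'=B$ almost surely on $W$.

Let $N_t$ be the event that $Y$ is a start or middle point with $B=c_t$. We have shown that $\Pr(N_0)>0$. Suppose that $\Pr(N_t)>0$ for some $t\le T$. Then $\Pr(N_t\cap W)>0$. On this event, almost surely, $A'=c_t$ and $Y'$ is not the start point. Since $c_t$ is not accepting, $Y'$ is not an end point either. By symmetry, with positive probability $Y$ is a middle point with $A=c_t$, and then $c_t\to B$. If $t<T$, this gives $\Pr(N_{t+1})>0$. If $t=T$, it is a contradiction, as no branch applies to $c_T$.

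\paragraph{Normalization}
Let $d$ exceed the dimension of the system by one. Fix a rational $o\in\Delta$ with $o_1>\dots>o_d>0$. Conjugate the system by the injective affine map $y\mapsto o+\tau\,(y,-\sum_iy_i)$. This preserves solutions in both directions, and for a small rational $\tau>0$ the result is normalized. \qed

\subsection*{Proof of Lemma~\ref{lem:menus}}

On $\Delta$, every affine function agrees with a linear one. So we may write $f_j(y)=A_jy$ for rational matrices $A_j$. Let $\rho_j(y)$ be the $\ell_\infty$-distance from $y$ to $P_j$. By linear programming duality, on $\Delta$ it is the maximum of a computable finite list of rational linear forms. Let $\kappa>0$ be a rational lower bound on the $\ell_\infty$-distance between distinct polytopes. Let $L\ge\max_j\lVert A_j\rVert_{\infty\to\infty}+2/\kappa$ be rational. For $y\in\Delta$, set
\[
F_k(y)=\max_j\big((A_jy)_k-L\rho_j(y)\big).
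\]
If $y^j\in P_j$ is a nearest point to $y$, the $j$-th term is at most $f(y^j)_k-2\rho_j(y)/\kappa$. Since $f(y^j)_k\le1$, this term can be positive only if $\rho_j(y)<\kappa/2$, which holds for at most one $j$.

If $y\in P_j$, the $j$-th term equals $f(y)_k>0$, and the others are not positive. This proves (a). Now let $y\in\Delta\setminus P$. Either $F^+(y)=0$, or there is a single $j$ with $\rho_j(y)<\kappa/2$. In the latter case $\rho_j(y)>0$, so $F_k^+(y)<f(y^j)_k$ for every $k$. Since $f(y^j)\in\Delta$, this proves (b).

Finally, let $\Psi_k(y)=\max_j\big((A_jy)_k+L\sum_{i\ne j}\rho_i(y)\big)$, so that $F_k=\Psi_k-L\sum_i\rho_i$. Define
\[
G(y)=\sum_l\Psi_l(y)+c\sum_iy_i,\qquad H_k(y)=\sum_{l\ne k}\Psi_l(y)+L\sum_i\rho_i(y)+c\sum_iy_i .
\]
Then $F_k=G-H_k$. A sum of maxima of linear forms expands into a maximum of linear forms, which gives the lists $\G$ and $\HH_k$. For $c$ large enough, all their coefficients are at least $1$. Appending the zero form to each $\HH_k$ gives (c). \qed

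\subsection*{Proof of Lemma~\ref{lem:complete}}

We first set up notation, which is also used in the next proof. Fix a normal-form device and a completely mixed profile of the extended game. For a player with signal $m$, let $m'$ be her opponent's signal, and define
\[
x(m)=\E[s\mid m],\qquad y(m)=\E[s'\mid m]=\E[x(m')\mid m],\qquad \lambda(m)=\E[q'\mid m].
\]
Given $m$, her own moves are independent of her opponent's signal and moves, and she observes nothing else. So, at all her infosets, she values finishing with $g$ at $g(y(m))$, quitting with $h$ at $h(y(m))+\lambda(m)$, and slipping at $-1$.

Slipping is never a best response. Indeed, staying yields a lottery over values that are at least $-1$, and a nonnegative one has positive probability.

Now let $(Y,Y')$ be a finitely supported solution. The device sends $Y$ to player $1$ and $Y'$ to player $2$. For small $\theta>0$, a player with signal $v$ behaves as follows.
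\begin{itemize}
\item At each $I_k$, she quits with probability $\theta^3$.
\item At $J_k$, she slips so that her overall probability of slipping at stage $k$ is $\theta(f(v)_k-f(v)_{k+1})$, where $f(v)_{d+1}=0$. This number is positive by normalization. It is achievable because $J_k$ is reached with probability $1-O(\theta)$.
\item In $\G$, she gives probability $\theta^3$ to each form except a fixed maximizer of $g(v)$, which gets the rest.
\item In $\HH_k$, she gives probability $\sqrt\theta$ to the zero form, and $\theta^3$ to each other form except a fixed maximizer of $h(v)$, which gets the rest.
\end{itemize}
Then $x(v)=\theta f(v)$ and $\lambda(v)\le d\theta^3$. By the definition of a solution and its symmetry, $y(v)=\theta v$ for both players. Hence, the fixed maximizers are best responses.

Suppose that she stays at $I_k$. She then finishes with value $\theta G(v)$ with probability $1-O(\theta)$, and she slips with probability $\theta f(v)_k+O(\theta^2)$. All other values are nonnegative. By Lemma~\ref{lem:menus}(a), staying is worth at least
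\[
\theta G(v)-\theta f(v)_k-O(\theta^2)=\theta H_k(v)-O(\theta^2).
\]
By Lemma~\ref{lem:menus}(c), quitting is worth at most
\[
(1-\sqrt\theta)\,\theta H_k(v)+d\theta^3\le\theta H_k(v)-\theta^{3/2}+d\theta^3 .
\]
So staying is strictly better for small $\theta$, and the profile is $\sqrt\theta$-perfect. As $\theta\to0$, it converges to a PE in which both players finish. \qed

\subsection*{Proof of Lemma~\ref{lem:sound}}

Let $C\ge1$ bound the lengths of the lists and all the coefficients of their forms. Fix a device and an $\eta$-perfect profile with $2Cd^2\eta\le1$. We regard the two players' signal sets as disjoint.

Call a signal \emph{calm} if, given that signal, staying is a best response at all of $I_1,\dots,I_d$. A player whose signal is not calm finishes with probability at most $\eta$. So it suffices to show that, if calm signals exist for arbitrarily small $\eta$, then the system has a solution.

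\paragraph{Step 1: the incentive inequality}
Let $m$ be calm, and abbreviate $y=y(m)$ and $\lambda=\lambda(m)$. Let $\sigma_k$ be the probability of slipping at $J_k$. Define $t_{d+1}=0$ and $t_k=\sigma_k+(1-\sigma_k)t_{k+1}$. Thus, $t_k$ is the probability of slipping from $J_k$ onwards if she never quits, and $x_k(m)\le t_k$.

Let $V_k$ be the value of staying at $I_k$, and let $V_{d+1}=G(y)$. Her expected utility at $I_{k+1}$ is at most $V_{k+1}$, because staying is a best response there. Her expected utility at the menu $\G$ is at most $V_{d+1}$. Hence, $V_k\le(1-\sigma_k)V_{k+1}-\sigma_k$. Backward induction and $G(y)\ge0$ give
\[
V_k\le(1-t_k)G(y)-t_k\le G(y)-x_k(m).
\]
After quitting at $I_k$, she picks a non-maximizing form with probability at most $C\eta$, and all forms are nonnegative at $y$. So quitting is worth at least $(1-C\eta)H_k(y)+\lambda$. Since staying is a best response,
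\begin{equation}\label{eq:incentive}
x_k(m)\le G(y)-(1-C\eta)H_k(y)-\lambda .
\end{equation}

\paragraph{Step 2: discarding the signals that are not calm}
Each slip has probability at most $\eta$, so $\norm{x(m')}\le d^2\eta$ for every signal $m'$. If $m'$ is not calm, there is a stage $k$ at which staying at $I_k$ has probability at most $\eta$. That player fails to quit only by slipping before stage $k$ or by staying at $I_k$. Hence, that player quits with probability at least $1-d\eta\ge\frac12$.

Let $\xi$ equal $x$ on calm signals and $0$ on the others. Let $\bar y(m)=\E[\xi(m')\mid m]$. Then $\bar y\le y$ coordinate-wise, and
\[
\norm{y-\bar y}\le d^2\eta\,\Pr(m'\text{ is not calm}\mid m)\le 2d^2\eta\lambda\le\lambda/C .
\]
It follows that $G(y)\le G(\bar y)+\lambda$. Moreover, $H_k(y)\ge H_k(\bar y)$ and $H_k(\bar y)\le C\norm{\bar y}$. So~\eqref{eq:incentive} gives, for every calm $m$ and every $k$,
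\begin{equation}\label{eq:clean}
\xi_k(m)\le F_k(\bar y(m))+C^2\eta\,\norm{\bar y(m)} .
\end{equation}

\paragraph{Step 3: removing the scale of the trembles}
Let $(m,m')$ be the two signals in uniformly random order, so that their law is symmetric. Put $u(m)=\norm{\xi(m)}$ and $\bar u(m)=\norm{\bar y(m)}=\E[u(m')\mid m]$. If $m$ is calm, then $u(m)>0$, because the profile is completely mixed. Then $\bar u(m)>0$ by~\eqref{eq:clean}. So, if some signal is calm, $\E[u(m)u(m')]>0$.

Let $\nu$ be the law obtained by weighting each pair by $u(m)u(m')$ and renormalizing. It is symmetric and supported on pairs of calm signals. Define
\[
X=\frac{\xi(m)}{u(m)}\in\Delta,\qquad Y=\frac{\bar y(m)}{\bar u(m)}\in\Delta,\qquad r=\frac{u(m)}{\bar u(m)},
\]
and define $X'$ and $Y'$ from $m'$ in the same way. By the choice of weights and the Cauchy--Schwarz inequality,
\begin{equation}\label{eq:tilt}
\E_\nu[X'\mid m]=Y,\qquad \E_\nu[r]=\frac{\E[u(m)^2]}{\E[u(m)u(m')]}\ge1 .
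\end{equation}
Since $F$ is positively homogeneous,~\eqref{eq:clean} implies that the vector
\[
R=F^+(Y)+C^2\eta\,(1,\dots,1)-rX
\]
is nonnegative. Let $e=C^2d\eta$. Summing coordinates and using Lemma~\ref{lem:menus}(a,b), we get
\[
0\le\norm R=\norm{F^+(Y)}+e-r\le1+e-r .
\]
In particular, $r\le1+e$. Together with $\E_\nu[r]\ge1$, this gives $\E_\nu|r-1|\le2e$ and $\E_\nu\norm R\le e$. It also gives the first inequality below, and the triangle inequality gives the second:
\begin{equation}\label{eq:approx}
\E_\nu\norm{F^+(Y)}\ge1-e,\qquad \E_\nu\norm{X-F^+(Y)}\le4e .
\end{equation}
By~\eqref{eq:tilt},~\eqref{eq:approx}, and the symmetry of $\nu$, every continuous $\psi:\Delta\to[-1,1]$ satisfies
\begin{equation}\label{eq:test}
\big\lVert\E_\nu\big[\psi(Y)\,(F^+(Y')-Y)\big]\big\rVert_1\le4e .
\end{equation}

\paragraph{Step 4: passing to the limit}
Suppose that calm signals exist for a sequence of devices and $\eta$-perfect profiles with $\eta\to0$. The constants $C$ and $d$ are fixed, so $e\to0$. Since $\Delta\times\Delta$ is compact, the laws of $(Y,Y')$ converge weakly along a subsequence, and the limit is symmetric.

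The map $F^+$ is continuous. So, in the limit,~\eqref{eq:approx} gives $\E\norm{F^+(Y)}\ge1$. By Lemma~\ref{lem:menus}(a,b), this means that $Y\in P$ and $F^+(Y)=f(Y)$ almost surely, and the same holds for $Y'$. Then~\eqref{eq:test} gives $\E[\psi(Y)(f(Y')-Y)]=0$ for every continuous $\psi$. That is, $\E[f(Y')\mid Y]=Y$, and the limit is a solution. \qed

\subsection*{Proofs of Theorems~\ref{thm:outcome} and~\ref{thm:payoff}}

Build $\Gamma_0$ from $\M$ using Lemmas~\ref{lem:machine} and~\ref{lem:menus}. Let $\hat u_i$ be player $i$'s utility after a positive affine rescaling into $[0,1]$. Rescaling does not change best responses. Neither does adding to a player's utility a term that depends only on her opponent's moves in $\Gamma_0$.

For Theorem~\ref{thm:outcome}, player $1$ first chooses between \emph{stop} and \emph{play}. Stopping leads to the leaf $z^*$, where both players get $\frac12$. Playing leads to the tree of $\Gamma_0$. There, player $2$ gets $\hat u_2$, and player $1$ gets
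\[
\tfrac14\hat u_1+\tfrac34\one[\text{player $2$ does not finish}].
\]

If $\M$ accepts, take the device and the profiles from the proof of Lemma~\ref{lem:complete}. Let player $1$ choose \emph{play} with probability $\theta$ for every signal. Player $2$'s beliefs are unchanged. Playing is worth at most $\frac14+O(\theta)$, so stopping is a best response. The limit is a PE that reaches $z^*$ with probability one.

If $\M$ rejects, consider an $\eta$-perfect profile $\beta$ for any device $\mu$. Given \emph{play}, the signals follow the device $\mu'(m_1,m_2)\propto\mu(m_1,m_2)\,\beta(\text{play}\mid m_1)$. Player $1$'s conditional beliefs are the same under $\mu$ and $\mu'$. Hence, the continuation of $\beta$ is an $\eta$-perfect profile of $\Gamma_0^{\mathrm{ext}}(\mu')$. By Lemma~\ref{lem:sound}, for small $\eta$, playing is worth at least $\frac34(1-\eta)>\frac12$ for every signal. So $z^*$ has probability at most $\eta$.

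For Theorem~\ref{thm:payoff}, keep the tree of $\Gamma_0$ and give player $i$ the utility
\[
\delta\,\hat u_i+(1-\delta)\one[\text{her opponent finishes}].
\]
If $\M$ accepts, Lemma~\ref{lem:complete} gives a PCE in which both players get at least $1-\delta$. If $\M$ rejects, Lemma~\ref{lem:sound} shows that, for small $\eta$, both get at most $\delta+\eta$ in every $\eta$-perfect profile of every extended game. \qed

\subsection*{Proofs of Corollaries~\ref{cor:sandwich},~\ref{cor:signals}, and~\ref{cor:semialg}}

For Corollary~\ref{cor:sandwich}, a membership algorithm would separate accepting from rejecting machines by Theorem~\ref{thm:outcome}. An estimation algorithm would do so by Theorem~\ref{thm:payoff} with $\delta<\frac12-\epsilon$.

For Corollary~\ref{cor:signals}, suppose that $K$ exists. For the game of Theorem~\ref{thm:outcome}, consider the following statement: for every $\eta>0$, there are a device with at most $K(\Gamma)$ signals per player and an $\eta$-perfect profile that reaches $z^*$ with probability at least $1-\eta$. This is a first-order sentence over the real field, so it is decidable \citep{tarski51}. It is true if $\M$ accepts and false if $\M$ rejects, a contradiction.

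For Corollary~\ref{cor:semialg}, take a machine that first increments its second counter. It then accepts if the initial value of its first counter is even, and rejects otherwise. The proof of Lemma~\ref{lem:machine} applies to any initial configuration. Let the counter coordinates of $c_0$ be $(\alpha,1)$, so that those of $c_1$ are $(\alpha,\frac12)$.

Only the start point and its image depend on $\alpha$, and they do so affinely. The distance to the start point is a maximum of $2d$ linear forms whose coefficients are affine in $\alpha$. By compactness, $\tau$, $\kappa$, $L$, $c$, and the rescaling of utilities can be chosen uniformly for $\alpha\in[0,1]$. If we keep repeated forms in the lists, the tree of Theorem~\ref{thm:outcome} does not depend on $\alpha$, and its utilities are affine in $\alpha$.

At $\alpha=2^{-n}$, the leaf $z^*$ is a PCE outcome if $n$ is even, and it is not an APCE outcome if $n$ is odd. So both sets of parameters have infinitely many connected components, whereas a semi-algebraic subset of $\R$ has finitely many. \qed

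\subsection*{Proof of Theorem~\ref{thm:revelation}}

Fix $\eta<1/\max_I|A(I)|$, a device, and an $\eta$-perfect or $\eta$-quasi-perfect profile $\beta$, as appropriate. Let $\gamma\in(0,\eta)$ be smaller than every probability in $\beta$. For a canonical signal $v=(a,B)$, let $b_v$ be the distribution that gives $\eta$ to each action in $B$, gives $\gamma$ to each other action different from $a$, and gives the rest to $a$.

\paragraph{Splitting}
At each infoset of the extended game, $\beta$ is a mixture of distributions $b_{(a,B)}$ in which $a$ is a best response. To see this, choose $a$ among the best responses with probability proportional to $\beta(a)-\gamma$. Independently, put each action $a'$ that is not a best response into $B$ with probability $(\beta(a')-\gamma)/(\eta-\gamma)$. The mean of $b_{(a,B)}$ is then $\beta$.

Enlarge the device as follows. It first draws the original signals. By perfect recall, these determine, for each infoset $I$ of $\Gamma$, what its owner would have been told upon reaching $I$. The device then draws $v_I$ from the corresponding mixture, independently across infosets. The owner of $I$ also receives $v_I$, and she plays $b_{v_I}$ there. No play visits an infoset twice. Hence, given the original signals, the distribution of play is unchanged.

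The recommended actions are still best responses. The pairs that a player has seen were generated from her original signals by independent noise. So they do not change her beliefs about the current node, the original signals, or her opponents' later behavior. With an extensive-form device and perfection, her own later pairs are still unknown to her and average to $\beta$. Thus, all values are unchanged. With quasi-perfection and either kind of device, her own later moves are optimized, and her pairs carry no information that is useful for this. Again, all values are unchanged. In this case, playing the recommended actions from any infoset onwards is an optimal continuation.

\paragraph{Merging}
Now withhold the original signals, which leaves a canonical device with the same outcome. Under perfection, the value of an action becomes an average of its previous values, with weights that do not depend on the action. Under quasi-perfection, the continuation that plays the recommended actions is still available, and no new continuation is. In both cases, the recommended actions remain best responses. All other actions have probability at most $\eta$, so the profile is $\eta$-perfect or $\eta$-quasi-perfect.

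Conversely, for any $0<\gamma<\eta$, a canonical device gives such a profile whenever its recommended actions are best responses to the behavior $b_v$. This condition is a finite system of polynomial inequalities in $\eta$, $\gamma$, and the probabilities of the device. The outcome is a polynomial in the same variables. Therefore, the set of limit outcomes is defined by a computable first-order formula over the reals, and quantifier elimination \citep{tarski51} concludes the proof. \qed

\subsection*{Proof of Theorem~\ref{thm:np}}

We reduce from 3SAT. Each player goes through her own tree without observing the other. At its root she chooses \emph{stay}, with utility $0$, or a \emph{marker}, with utility $-1$, or a \emph{test}. Below, $\ell$ and $\ell'$ are leaves of the opponent's tree, $S$ is a set of such leaves, and $\pi(\cdot)$ denotes the probability of leaves in a completely mixed profile.
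\begin{itemize}
\item A \emph{linear test} $(\ell,S)$ pays $\one[\ell]-2\cdot\one[S]$. Staying is at least as good if and only if $\pi(\ell)\le2\pi(S)$.
\item A \emph{product test} $(\ell,\ell')$ is followed by a choice between \emph{hold}, which pays $\one[\ell]$, and \emph{slip}, which pays $\one[\ell]-2\cdot\one[\ell']$. Holding is strictly better. If $\sigma$ is the probability of slipping after the test, staying is at least as good as the test if and only if $\pi(\ell)\le2\sigma\pi(\ell')$.
\end{itemize}
The pure profile in question stays at both roots and holds after every product test.

\paragraph{Comparisons}
Let $a,b$ be markers of one player, and let $\ell,\ell'$ be markers of the other. The \emph{comparison} $\ell/\ell'\preceq a/b$ consists of three tests. The owner of $a$ and $b$ has a new product test $(\ell,\ell')$, with leaves $\mathrm{hold}$ and $\mathrm{slip}$. Her opponent has the linear tests $(\mathrm{slip},\{a\})$ and $(b,\{\mathrm{hold}\})$.

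If staying is a best response for both players, then $\sigma\le\pi(\mathrm{slip})/\pi(\mathrm{hold})\le4\pi(a)/\pi(b)$. Hence, $\pi(\ell)/\pi(\ell')\le8\pi(a)/\pi(b)$.

Conversely, suppose that $\pi(\ell)/\pi(\ell')\le\pi(a)/\pi(b)\le1$. Set $\pi(\mathrm{slip})=\pi(a)$ and $\pi(\mathrm{hold})=\pi(b)$. Then $\pi(a)/(2\pi(b))\le\sigma\le\pi(a)/\pi(b)$, and none of the three tests is better than staying.

\paragraph{The game}
Player $1$ has markers $o$ and $w$, and a marker for each literal $x_i$ and $\neg x_i$. Player $2$ has markers $p_0,\dots,p_3$, and a marker $r_i$ for each variable. We include the comparisons
\[
p_{j+1}/p_j\preceq w/o\quad(j=0,1,2),\qquad x_i/o\preceq r_i/p_0,\qquad \neg x_i/o\preceq p_3/r_i .
\]
Player $2$ also has one further product test $(w,o)$, and a linear test $(w,S)$ for each clause, where $S$ is its set of literals.

\paragraph{Correctness}
Suppose that the pure profile is a PE. Then staying is a best response along a sequence of completely mixed profiles converging to it. The further product test gives $\epsilon:=\pi(w)/\pi(o)\to0$ along this sequence. The comparisons give
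\[
\frac{\pi(x_i)}{\pi(o)}\cdot\frac{\pi(\neg x_i)}{\pi(o)}\le 8^2\,\frac{\pi(p_3)}{\pi(p_0)}\le8^5\epsilon^3 .
\]
Every clause has a literal $l$ with $\pi(l)/\pi(o)\ge\epsilon/6$. For small $\epsilon$, two complementary literals cannot both have this property. Hence, the formula is satisfiable.

Conversely, fix a satisfying assignment. Let $\pi(o)=\theta$ and $\pi(w)=\theta^2$. Give probability $\theta^2$ to true literals and $\theta^3$ to false ones. Let $\pi(p_j)=\theta^{j+1}$ and $\pi(r_i)=\pi(x_i)$. In every comparison, the two ratios are equal, and they are $\theta$ or $\theta^2$. Choose the probabilities of its hold and slip leaves as above. Give probability $\theta$ to every other test, and let $\sigma=\theta$ after the further product test. Staying is then a best response for both players, and the profile converges to the pure one as $\theta\to0$. So the pure profile is a PE.

\paragraph{Welfare}
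Finally, add $10$ to a player's utility whenever her opponent stays. This does not change best responses. Social welfare is $20$ when both players stay, and at most $12$ otherwise. So an EFPCE with welfare $20$ always recommends staying at the roots. It also always recommends holding, which is strictly better than slipping in every completely mixed profile. Its device is therefore a point mass, and its extended game is the original game. Hence, such an EFPCE exists if and only if the pure profile is a PE. \qed

\end{document}
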